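\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Multi-speed spherical vortices]{Multi-speed spherical vortices\\ of the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations in $\R^3$. Given any finite family of coaxial Hill spherical vortices with distinct speeds, we construct a solution which converges to their sum as $t\to+\infty$, up to translations of size $o(t)$. The radii and strengths are arbitrary and the relative speeds may be small. When the strengths are ordered like the speeds, we prescribe the trajectories exactly and the solution has bounded vorticity.
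\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the incompressible Euler equations in $\R^3$ for axisymmetric flows without swirl. In cylindrical coordinates $(r,\vartheta,z)$, the vorticity of such a flow is $r\xi e_\vartheta$, where $\xi=\xi(t,r,z)$ solves
\begin{equation}\label{E}\tag{E}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=u[\xi]:=\operatorname{curl}(-\Delta)^{-1}(r\xi e_\vartheta).
\end{equation}

This equation is the basic model for the motion of vortex rings. Its best known travelling wave is the spherical vortex of Hill \cite{Hi}: for a strength $\lambda\neq0$ and a radius $a>0$, the function
\[
\lambda\one_{\{|x-Wte_z|<a\}},\qquad W=\tfrac{2}{15}\lambda a^2,
\]
is a solution.

A single Hill vortex is well understood. It has a variational characterization \cite{AF,FT}, it is orbitally stable \cite{Ch}, and its perturbations may shed long tails \cite{CJ,MoMo}. Less is known about several vortices. There are clusters of thin rings which all travel at the same speed \cite{ALW}, and the leapfrogging of thin rings was justified on finite time intervals in \cite{DPMW}. Abe, Jeong and Yao \cite{AJY} proved the stability of ordered sums of Lamb dipoles, the planar counterparts of Hill vortices. Sim \cite{Si} proved the stability of a symmetric pair of Hill vortices moving apart. Such theorems keep a solution near a sum of waves, but they do not say whether a solution can \emph{converge} to this sum. In the plane, a solution asymptotic to two concentrated vortex pairs moving in opposite directions was built in \cite{DPMP}. We know of no result of this kind in three dimensions.

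For dispersive equations, solutions which converge to a sum of waves are called multi-solitons, and their construction is classical \cite{CMM,Ma,MM,Me}. The aim of this paper is to construct them for \eqref{E}.

Our starting point is the work of Delebecque, Le Coz and Weish\"aupl \cite{DLW} on Schr\"odinger systems in which each wave is carried by its own component. They solve the system backward in time and combine two kinds of conservation laws. The mass of each component is conserved separately, while the momentum is conserved only globally and has to be localized around each wave. A sum of vortex patches has the same structure. Each patch is a component with its own conserved volume, and the patches share only the energy and the momentum (or impulse).

\subsection{The results}

For $j=1,\dots,N$, fix $\lambda_j\neq0$ and $a_j>0$. We denote by $B_j(Z)$ the ball of radius $a_j$ centred at $Ze_z$, and we set
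\[
H_j(Z)=\lambda_j\one_{B_j(Z)},\qquad W_j=\tfrac2{15}\lambda_ja_j^2 .
\]
Distances will be measured in the norm
\[
\|\zeta\|_*=\|(1+r^2)\zeta\|_{L^1(\R^3)}+\|u[\zeta]\|_{L^2(\R^3)}+\|u[\zeta]\|_{L^\infty(\R^3)}.
\]
A \emph{patch solution} is a function $\xi(t)=\sum_j\lambda_j\one_{A_j(t)}$, with disjoint axisymmetric measurable sets $A_j(t)$, which has the following properties. The norm $\|\xi(t)\|_*$ is locally bounded in time, $u[\xi]$ is a weak solution of the Euler equations, and the sets $A_j(t)$ are transported by the flow of $u[\xi]$. This flow is well defined because $u[\xi]$ is bounded and locally log-Lipschitz.

\begin{theorem}\label{thm1}
Let $N\geq2$ and assume that $W_1,\dots,W_N$ are pairwise distinct. Then there exist $C,T_0>0$, a patch solution $\xi$ on $[T_0,+\infty)$ and functions $z_j$ such that, with $\delta=4^{-N}$, for all $t\geq T_0$,
\[
\Big\|\xi(t)-\sum_{j=1}^NH_j(z_j(t))\Big\|_*+\sum_{j=1}^N\Big|\frac{z_j(t)}t-W_j\Big|\leq Ct^{-\delta}.
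\]
\end{theorem}

\begin{theorem}\label{thm2}
Assume in addition that
\begin{equation}\label{order}
|\lambda_j|\leq|\lambda_k|\quad\text{whenever}\quad 0<W_j/W_k<1 .
\end{equation}
Then for any $x_1,\dots,x_N\in\R$ there exist $C,T_0>0$ and a patch solution $\xi$ on $[T_0,+\infty)$, supported in $\{r\leq C\}$, such that for all $t\geq T_0$,
\[
\Big\|\xi(t)-\sum_{j=1}^NH_j(W_jt+x_j)\Big\|_*\leq Ct^{-1/2}.
\]
\end{theorem}

\begin{remark}
Condition \eqref{order} holds if all the $|\lambda_j|$ are equal, if all the radii are equal, or for any two vortices moving in opposite directions. The solution of Theorem~\ref{thm2} has bounded vorticity, so it lies in the uniqueness class of \cite{Da,UY} and extends to all $t\in\R$. Without \eqref{order}, we do not prescribe the positions beyond their leading order, and the vorticity is only known to be locally bounded. In neither case do we claim that the patches are bounded in the $z$ direction, or that the asymptotic behaviour determines the solution.
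\end{remark}

As in \cite{DLW,MM,Me}, we solve \eqref{E} backward from exact sums of waves at times $T^n\to+\infty$. We then need
\begin{itemize}
\item estimates on $[T_0,T^n]$ which are uniform in $n$,
\item a compactness argument to pass to the limit.
\end{itemize}
The uniform estimates meet two obstacles. First, the vortices interact at the rate $t^{-3}$ instead of exponentially, so a Gronwall argument with a large constant is of no use. Second, a vortex may swallow fluid of higher strength shed by another one, and this destroys the coercivity of its action.

Both are resolved by a triangular structure. Backward in time, shed fluid passes only from slower vortices to faster ones. We therefore localize the energy as well as the momentum, and estimate the vortices one after the other, starting from the slowest. The momentum leaving a vortex has a good sign and absorbs the errors. The foreign fluid entering it is controlled by the conserved volumes of the components already treated.

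\begin{remark}
One-way transfer between ordered waves is a known mechanism. It underlies the monotonicity formulas of \cite{MMT,Ma} for KdV equations, and it is used forward in time in \cite{AJY}, together with an accounting of the exchanges between dipoles. We also borrow the five-dimensional formulation of Ni \cite{Ni}, a stability inequality of Frank and Lieb \cite{FL}, and a topological argument in the manner of \cite{CMM}.
\end{remark}

Section~\ref{sec:exist} derives the theorems from the uniform estimates, which are established in Section~\ref{sec:unif}. The compactness result is proved in Appendix~\ref{app}.

\section{Existence of multi-speed spherical vortices}\label{sec:exist}

The two theorems are proved together. In the \emph{general case} (Theorem~\ref{thm1}) we set $\kappa=6\cdot4^{-N}<1$ and $x_j=0$. In the \emph{ordered case} (Theorem~\ref{thm2}) we set $\kappa=3/2$.

We use the following Cauchy theory \cite{Da,UY}. If $\xi_0$ is axisymmetric and $\xi_0,r\xi_0\in L^1\cap L^\infty(\R^3)$, then \eqref{E} has a unique global solution in this class, and it is transported by the volume preserving flow of $u$. If $\xi_0$ has compact support, so does $\xi(t)$. On bounded time intervals, the size of this support is controlled by that of $\xi_0$ and by $\|\xi_0\|_\infty$.

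Following \cite{Ni}, we also regard a function of $(r,z)$ as a function of $X=(X',z)\in\R^4\times\R$, with $r=|X'|$. Then $dX=\pi r^2dx$. \emph{From now on, integrals, convolutions and the norm $\|\cdot\|_1$ are taken in $\R^5$, whereas $|S|$ is the volume of a set $S$ in $\R^3$.} The Biot--Savart law becomes
\begin{equation}\label{BS}
u^r=-r\partial_z\varphi,\qquad u^z=2\varphi+r\partial_r\varphi,\qquad \varphi=G*\xi,\qquad G(X)=\frac1{8\pi^2|X|^3}.
\end{equation}
Up to a factor $2\pi$, the momentum and the kinetic energy are
\[
M(\xi)=\int\xi,\qquad E(\xi)=\int\varphi\,\xi=\pi\|u[\xi]\|_{L^2(\R^3)}^2 .
\]
The potential $G*H_j(0)$ equals $\lambda_j(a_j^2/6-|X|^2/10)$ in the ball and $\lambda_ja_j^5/(15|X|^3)$ outside. Hence $u[H_j(0)]$ is Lipschitz, belongs to $H^1(\R^3)$ and is $O((1+|x|)^{-3})$. Moreover, $\bar M_j=M(H_j(0))$ and $\bar E_j=E(H_j(0))$ satisfy
\begin{equation}\label{poh}
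\tfrac75\bar E_j=W_j\bar M_j .
\end{equation}
We shall also need, for axisymmetric $\zeta$, the inequalities
\begin{gather}
\big\||\cdot|^{-s}*\zeta\big\|_\infty\leq C\|\zeta\|_1^{1-s/5}\|\zeta\|_\infty^{s/5}\qquad(0<s<5),\label{conv}\\
\|u[\zeta]\|_\infty\leq C\|\zeta\|_1^{1/4}\|\zeta\|_{L^1(\R^3)}^{1/4}\|\zeta\|_\infty^{1/2}.\label{FS}
\end{gather}
The first is elementary, and the second is due to Feng and \v Sver\'ak \cite{FS}.

\begin{proposition}[Uniform estimates]\label{prop:unif}
There exist $C,T_0>0$ such that for each $T>T_0$ there is a patch solution on $[T_0,T]$ with the following property. For every $t\in[T_0,T]$ there are $Z_1(t),\dots,Z_N(t)$ such that
\begin{gather}
\Big\|\xi(t)-\sum_jH_j(Z_j(t))\Big\|_1\leq Ct^{-\kappa},\qquad |A_j(t)\triangle B_j(Z_j(t))|\leq Ct^{-\kappa/2},\label{U1}\\
|Z_j(t)-W_jt-x_j|\leq Ct^{1-\kappa}.\label{U2}
\end{gather}
In the ordered case, $\xi$ is moreover supported in $\{r\leq C\}$.
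\end{proposition}

\begin{proposition}[Compactness]\label{prop:comp}
Let $\xi^n=\sum_j\lambda_j\one_{A_j^n}$ be patch solutions on a compact interval, with $\|(1+r^2)\xi^n(t)\|_{L^1(\R^3)}$ uniformly bounded. Along a subsequence, $\one_{A_j^n(t)}$ converges weakly-$*$ in $L^\infty$, for every $t$, to some $\eta_j(t)$. The field $u[\sum_j\lambda_j\eta_j]$ is a bounded, locally log-Lipschitz weak solution of the Euler equations. Its flow preserves volume and transports each $\eta_j$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm1} and~\ref{thm2}]
Take $T^n\to+\infty$ and the corresponding solutions of Proposition~\ref{prop:unif}. Proposition~\ref{prop:comp} and a diagonal extraction give limits $\eta_j\geq0$ on $[T_0,+\infty)$, with $\sum_j\eta_j\leq1$. Set $\xi=\sum_j\lambda_j\eta_j$.

For fixed $t$, let $(z_j(t))_j$ be a limit point of $(Z_j^n(t))_j$. It satisfies \eqref{U2}. By weak lower semicontinuity, $\eps(t)=\xi(t)-\sum_jH_j(z_j(t))$ satisfies
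\[
\|\eps(t)\|_1\leq Ct^{-\kappa},\qquad \|\eta_j(t)-\one_{B_j(z_j(t))}\|_{L^1(\R^3)}\leq Ct^{-\kappa/2}.
\]
The quantity $\|\eta_j(1-\eta_j)\|_{L^1(\R^3)}$ is constant in time and is bounded by the last norm. It therefore vanishes, and $\xi$ is a patch solution.

By \eqref{conv} and \eqref{FS}, we have $\|u[\eps]\|_{L^2}\leq Ct^{-7\kappa/10}$ and $\|u[\eps]\|_\infty\leq Ct^{-3\kappa/8}$. Thus $\|\eps(t)\|_*\leq Ct^{-3\kappa/8}$, which proves Theorem~\ref{thm1}.

In the ordered case, $3\kappa/8>1/2$ and $|z_j(t)-W_jt-x_j|\leq Ct^{-1/2}$. Since $Z\mapsto H_j(Z)$ is Lipschitz for $\|\cdot\|_*$, and the bound on the support passes to the limit, Theorem~\ref{thm2} follows.
\end{proof}

\section{Uniform estimates}\label{sec:unif}

Choose $\sigma>0$ such that $|W_j|\geq10\sigma$ and $|W_j-W_k|\geq10\sigma$ for all $j\neq k$. In this section, $T$ is large and $\xi$ is the compactly supported patch solution with final data
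\[
A_j(T)=B_j(W_jT+y_j),\qquad |y_j|\leq\sigma T/2 .
\]

\subsection{The bootstrap argument}

Fix $\gamma\in C_c^\infty(-3\sigma,3\sigma)$ with $\gamma(s)=s$ for $|s|\leq2\sigma$. We follow the positions of the vortices by means of
\[
q_j(t)=\frac1{\bar M_j}\int g_j\,\xi(t),\qquad g_j(t,X)=t\,\gamma\Big(\frac zt-W_j\Big).
\]
These functions are of class $C^1$, and $q_j(T)=y_j$. Our bootstrap assumption at time $t$ is that there exist $\tilde Z_1,\dots,\tilde Z_N$ with
\begin{equation}\label{B}
|\tilde Z_j-W_jt|\leq\sigma t,\qquad\Big\|\xi(t)-\sum_jH_j(\tilde Z_j)\Big\|_1\leq\alpha .
\end{equation}

\begin{proposition}[Bootstrap]\label{prop:boot}
There exist $\alpha,C,T_1>0$ with the following property. Let $T_1\leq t_0\leq T$, and assume that \eqref{B} holds on $[t_0,T]$. Then for each $t\in[t_0,T]$ there are $Z_j(t)$ satisfying \eqref{U1} and
\begin{equation}\label{pos}
|q_j(t)-(Z_j(t)-W_jt)|\leq Ct^{1-\kappa},\qquad|\dot q_j(t)|\leq Ct^{-\kappa}.
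\end{equation}
In the ordered case with $y_j=x_j$, the solution is supported in $\{r\leq C\}$ on $[t_0,T]$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:unif}]
Take $T_0\geq T_1$ so large that $CT_0^{-\kappa}\leq\min(\alpha/2,\sigma/4)$. Let $t_*=t_*(y)$ be the smallest time in $[T_0,T]$ such that
\begin{equation}\label{box}
\max_j|q_j(t)|\leq\sigma t/2\qquad\text{for all }t\in[t_*,T].
\end{equation}
We claim that \eqref{B} holds on $[t_*,T]$. It holds at $T$, and it is a closed condition because $\xi$ is continuous in $L^1(\R^5)$. Suppose that it holds on $[t_0,T]$ with $t_0>t_*$. Then \eqref{U1}, \eqref{pos} and \eqref{box} give \eqref{B} at $t_0$ with $3\sigma/4$ and $\alpha/2$ in place of $\sigma$ and $\alpha$. So it persists slightly before $t_0$, and the claim follows. In particular, \eqref{U1} and \eqref{pos} hold on $[t_*,T]$.

In the ordered case, take $y_j=x_j$. Integrating $\dot q_j$ gives $|q_j(t)-x_j|\leq2Ct^{-1/2}$ on $[t_*,T]$. For $T_0$ large, the inequality \eqref{box} is then strict, so that $t_*=T_0$. Estimate \eqref{U2} follows from \eqref{pos}.

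In the general case, suppose that $t_*(y)>T_0$ for all $y$ in the cube $K=[-\sigma T/2,\sigma T/2]^N$. Then equality holds in \eqref{box} at $t_*$. If $|q_j(t)|=\sigma t/2$ at some $t\in[t_*,T]$, then $\frac d{dt}(|q_j|-\sigma t/2)\leq-\sigma/4$ at that time. Hence \eqref{box} is strict on $(t_*,T]$ and fails just before $t_*$. Also, $t_*=T$ for $y\in\partial K$.

By Proposition~\ref{prop:comp} and uniqueness, $q=(q_j)_j$ depends continuously on $y$ for each $t$. The dependence is uniform on $[T_0,T]$, since these functions of $t$ are equi-Lipschitz. It follows that $t_*$ is continuous on $K$. The map $y\mapsto Tq(t_*)/t_*$ is then a retraction of $K$ onto $\partial K$, which contradicts Brouwer's theorem.

Thus $t_*(y)=T_0$ for some $y$. Integrating $\dot q_j$ from $T_0$ gives $|q_j(t)|\leq\sigma T_0/2+Ct^{1-\kappa}$, and \eqref{U2} follows from \eqref{pos}.
\end{proof}

It remains to prove Proposition~\ref{prop:boot}. We assume from now on that \eqref{B} holds on $[t_0,T]$, and all times lie in this interval.

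We number the vortices so that the positive speeds are $W_1<\dots<W_\ell$, and we write the estimates for $k\leq\ell$. The other vortices are handled by the symmetry $\xi(t,r,z)\mapsto-\xi(t,r,-z)$ of \eqref{E}.

We shall choose a small $\theta\in(0,\sigma)$, then a large $R$ and a small $\alpha\leq1$, and finally a large $T_1$. Until the end of Section~\ref{sec:cons}, the constants $c,C>0$ do not depend on these choices.

\subsection{Localization}

Define the \emph{cores}
\[
J_j(t)=\{|z-W_jt|\leq2\sigma t,\ r\leq R\}.
\]

\begin{lemma}\label{lem:loc}
If $R\geq\max_ja_j$ and $T_1$ are large enough and $\alpha$ is small enough, depending on $\theta$, then
\begin{gather}
\|\xi\|_1+\|u\|_\infty+\|\nabla\varphi\|_\infty+\big\||\cdot|^{-3}*|\xi|\big\|_\infty\leq C,\label{bdd}\\
|u|+\big(|\cdot|^{-2}+|\cdot|^{-3}\big)*|\xi|\leq\theta\qquad\text{outside }\textstyle\bigcup_jJ_j(t).\label{small}
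\end{gather}
Moreover,
\begin{equation}\label{oneway}
\begin{aligned}
A_k(t)&\subset\{z>(W_k-4\sigma)t\}&&\text{for }k\leq\ell,\\
A_k(t)&\subset\{z<(W_k+4\sigma)t\}&&\text{for }k>\ell .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The norms of $\xi$ in $L^\infty$ and $L^1(\R^3)$ are conserved. So \eqref{bdd} follows from \eqref{B}, \eqref{conv} and \eqref{FS}.

A point outside the cores is at distance at least $\min(R,\sigma t)$ from every centre $\tilde Z_je_z$. The contribution of $\sum_jH_j(\tilde Z_j)$ to \eqref{small} is therefore $O(\min(R,\sigma t)^{-2})$. The remainder contributes $O(\alpha^{1/4})$, by \eqref{conv} and \eqref{FS}.

Let $k\leq\ell$ and $v=W_k-4\sigma\geq6\sigma$. The plane $z=vt$ meets no core. Along a trajectory, $\frac d{dt}(z-vt)\leq\theta-v<0$ whenever it touches this plane. Hence a trajectory with $z(T)>vT$ satisfies $z(t)>vt$ on $[t_0,T]$. The case $k>\ell$ is symmetric.
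\end{proof}

Behind the $k$-th vortex we place the \emph{wall}
\[
I_k(t)=\{W_k-5\sigma\leq z/t\leq W_k-4\sigma\}.
\]
The walls do not meet the cores. Let $\beta_k$ be the continuous function of $z/t$ which equals $0$ below $I_k$, equals $1$ above $I_k$, and is affine in between. We set
\[
\chi_k=\beta_k-\beta_{k+1},\qquad\text{with }\beta_{\ell+1}=0 .
\]
Then $\chi_k=1$ for $|z-W_kt|\leq4\sigma t$, and $\chi_k$ vanishes on the other cores. By \eqref{oneway}:
\begin{itemize}
\item only the patches $A_1,\dots,A_k$ can meet the support of $\chi_k$, so that $\xi\geq0$ there;
\item no patch meets $I_1$;
\item $\sum_{k\leq\ell}\chi_k=1$ on $A_1\cup\dots\cup A_\ell$.
\end{itemize}

The localized energy, momentum and action are
\[
\cE_k=\int\chi_k\varphi\,\xi,\qquad\cM_k=\int\chi_k\xi,\qquad\cS_k=\cE_k-W_k\cM_k .
\]
The flux through the $k$-th wall is measured by
\[
\Phi_k(t)=\int_t^T\frac{w_k(s)}s\,ds,\qquad w_k(t)=\int_{I_k(t)}\xi(t)\geq0 .
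\]
Note that $\Phi_1=0$. We set $\Phi_{\ell+1}=0$.

\subsection{Energy estimates and coercivity}

We use the following case of a theorem of Frank and Lieb \cite{FL} (see also \cite{BC,FP}). There is $c>0$ such that, if $\rho\in L^1(\R^5)$, $0\leq\rho\leq1$, $\rho\neq0$, and $D\subset\R^5$ is a ball of measure $\|\rho\|_1$, then
\begin{equation}\label{FL}
E(\rho)\leq E(\one_D)-c\,\|\rho\|_1^{-3/5}\inf_{X_0\in\R^5}\|\rho-\one_{D+X_0}\|_1^2 .
\end{equation}

At a fixed time, we split $\chi_k\xi$ into three parts. The main part is
\[
\zeta_k=\min(\xi,\lambda_k)\one_{J_k}.
\]
The other two are the excess of strength in the core and the tail, with momenta
\[
\mu_k=\int_{J_k}(\xi-\lambda_k)_+,\qquad\tau_k=\int_{J_k^c}\chi_k\xi .
\]
Thus $\cM_k=M(\zeta_k)+\mu_k+\tau_k$.

By \eqref{B}, we have $\|\zeta_k-H_k(\tilde Z_k)\|_1\leq\alpha$. For $\alpha<\bar M_k/2$, we can therefore define $Z_k(t)$ as a point achieving
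\[
d_k=\min_{Z\in\R}\|\zeta_k-H_k(Z)\|_1\leq\alpha .
\]
The balls $B_k(Z_k)$ and $B_k(\tilde Z_k)$ must overlap, so $|Z_k-\tilde Z_k|\leq2a_k$. For $T_1$ large, it follows that $B_k(Z_k)\subset J_k$. We also have
\begin{equation}\label{dist}
\|\chi_k\xi-H_k(Z_k)\|_1\leq d_k+\mu_k+\tau_k .
\end{equation}

\begin{lemma}[Coercivity]\label{lem:coer}
For $\alpha$ small enough,
\[
\cS_k\leq\bar E_k-W_k\bar M_k-c(d_k^2+\tau_k)+C(\mu_k+t^{-3})+C\alpha|\cM_k-\bar M_k| .
\]
\end{lemma}

\begin{proof}
We have
\[
\cE_k=E(\xi\one_{J_k})+\int_{J_k^c}\big(G*(\xi\one_{J_k})\big)\xi+\int_{J_k^c}\chi_k\varphi\,\xi .
\]
By \eqref{small}, the last term is at most $\theta\tau_k$. In the middle term, the region where $\chi_k=1$ also contributes at most $\theta\tau_k$. The remaining region is at distance at least $2\sigma t$ from $J_k$ and contributes $O(t^{-3})$. By \eqref{bdd}, $E(\xi\one_{J_k})\leq E(\zeta_k)+C\mu_k$. With $m=M(\zeta_k)$, this gives
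\begin{equation}\label{c1}
\cS_k\leq E(\zeta_k)-W_km-(W_k-2\theta)\tau_k+C(\mu_k+t^{-3}).
\end{equation}

We apply \eqref{FL} to $\zeta_k/\lambda_k$. By scaling and \eqref{poh},
\[
E(\lambda_k\one_D)=\bar E_k(m/\bar M_k)^{7/5}=\bar E_k+W_k(m-\bar M_k)+O\big((m-\bar M_k)^2\big).
\]
The ball in \eqref{FL} can be centred on the axis at the cost of a factor $3$ in the distance. Indeed, let $b=\|\zeta_k-\lambda_k\one_{D'}\|_1$ for a translate $D'$ of $D$. The mirror image $D''$ of $D'$ under $X'\mapsto-X'$ gives the same value, so $\lambda_k\|\one_{D'}-\one_{D''}\|_1\leq2b$. The translate of $D$ centred halfway between them lies on the axis, and it is at least as close to $D'$ as $D''$ is.

Replacing the radius of this ball by $a_k$ costs $|m-\bar M_k|$ in $L^1$. Hence
\begin{equation}\label{c2}
E(\zeta_k)-W_km\leq\bar E_k-W_k\bar M_k-cd_k^2+C(m-\bar M_k)^2 .
\end{equation}
Finally, since $|m-\bar M_k|\leq\alpha$,
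\[
(m-\bar M_k)^2\leq\alpha\big(|\cM_k-\bar M_k|+\mu_k+\tau_k\big).
\]
As $W_k-2\theta\geq W_k/2$, the lemma follows from \eqref{c1} and \eqref{c2}.
\end{proof}

\subsection{Almost-conservation of the localized energy and momentum}\label{sec:cons}

Let $U=(-X'\partial_z\varphi,\,u^z)$ be the velocity lifted to $\R^5$, so that $|U|=|u|$. Since $dX=\pi r^2dx$ and $u^r/r=-\partial_z\varphi$, equation \eqref{E} gives, for Lipschitz $g$,
\begin{equation}\label{evol}
\frac d{dt}\int g\,\xi=\int(\partial_tg+Lg)\,\xi,\qquad Lg:=U\cdot\nabla g-2g\,\partial_z\varphi .
\end{equation}
By \eqref{BS}, we have $L\varphi=0$. Since $\partial_zG$ is odd, we also have
\begin{equation}\label{anti}
2\int g\,\partial_z\varphi\,\xi=\iint\partial_zG(X-Y)\big(g(X)-g(Y)\big)\xi(X)\xi(Y).
\end{equation}
The identities below hold for almost every $t$ and in integrated form. They are justified by regularizing $G$ and $\beta_k$, because $\xi$ is bounded with compact support and $G\in W^{1,1}_{\rm loc}(\R^5)$.

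\begin{lemma}\label{lem:cons}
For $\theta$ small enough,
\begin{gather}
-\frac Ctw_k-Ct^{-4}\leq\frac d{dt}\int\beta_k\xi\leq-\frac{w_k}t+Ct^{-4},\label{dM}\\
\Big|\frac d{dt}\int\beta_k\varphi\,\xi\Big|\leq\frac{C\theta}tw_k+Ct^{-4}.\label{dE}
\end{gather}
\end{lemma}

\begin{proof}
We drop the index $k$. If two points outside the wall give different values of $\beta$, they lie on opposite sides of it. Hence
\begin{equation}\label{ramp}
|\beta(X)-\beta(Y)|\leq\frac{|X-Y|}{\sigma t}\big(\one_I(X)+\one_I(Y)\big)+\one_{\{|X-Y|\geq\sigma t\}} .
\end{equation}
Together with \eqref{bdd} and \eqref{small}, this yields
\begin{equation}\label{star}
\iint\frac{|\beta(X)-\beta(Y)|}{|X-Y|^4}|\xi(X)||\xi(Y)|\leq\frac{C\theta}tw+Ct^{-4}.
\end{equation}

\emph{The momentum.} By \eqref{evol},
\[
\frac d{dt}\int\beta\xi=\frac1{\sigma t}\int_I\Big(u^z-\frac zt\Big)\xi-2\int\beta\,\partial_z\varphi\,\xi .
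\]
On the wall, $\xi\geq0$ and $-C\leq u^z-z/t\leq-4\sigma$. The last term is controlled by \eqref{anti} and \eqref{star}. This proves \eqref{dM}.

\emph{The energy.} We apply \eqref{evol} in each variable of $\iint G(X-Y)\beta(X)\xi(X)\xi(Y)$ and get
\[
\frac d{dt}\int\beta\varphi\,\xi=\int\big(\varphi\,\partial_t\beta+L(\beta\varphi)\big)\xi+\int L\big(G*(\beta\xi)\big)\,\xi .
\]
Since $L\varphi=0$, we have $L(\beta\varphi)=\varphi\,u^z\partial_z\beta$, and we may subtract $\int\beta(L\varphi)\xi$ from the last integral. The derivative is therefore $F_1+F_2+F_3$, where
\begin{align*}
F_1&=\frac1{\sigma t}\int_I\Big(u^z-\frac zt\Big)\varphi\,\xi,\\
F_2&=\iint U(X)\cdot\nabla G(X-Y)\big(\beta(Y)-\beta(X)\big)\xi(X)\xi(Y),\\
F_3&=-2\iint\partial_z\varphi(X)\,G(X-Y)\big(\beta(Y)-\beta(X)\big)\xi(X)\xi(Y).
\end{align*}
By \eqref{small}, $|F_1|\leq C\theta w/t$. The term $F_2$ is controlled by \eqref{bdd} and \eqref{star}.

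In $F_3$, write $G=G_1+G_2$ with $G_2(X)=(8\pi^2)^{-1}\max(|X|,\sigma t)^{-3}$. We have $0\leq G_1\leq G$, and $G_1$ vanishes for $|X|\geq\sigma t$. By \eqref{ramp}, \eqref{bdd} and \eqref{small}, the contribution of $G_1$ is at most
\[
\frac Ct\int_I\big(|\cdot|^{-2}*|\xi|\big)\xi\leq\frac{C\theta}tw .
\]
The contribution of $G_2$ is $-2\int h\,\partial_z\varphi\,\xi$, where
\[
h(X)=\int G_2(X-Y)\big(\beta(Y)-\beta(X)\big)\xi(Y)\,dY,\qquad\|\nabla h\|_\infty\leq Ct^{-4}.
\]
By \eqref{anti} and \eqref{bdd}, it is $O(t^{-4})$. This proves \eqref{dE}.
\end{proof}

Combining the last two lemmas gives the main estimate.

\begin{lemma}\label{lem:key}
For $\theta$, and then $\alpha$, small enough, we have for all $k\leq\ell$
\begin{equation}\label{key}
d_k^2+\tau_k+\Phi_{k+1}\leq C\big(\Phi_k+\mu_k+t^{-3}\big).
\end{equation}
\end{lemma}

\begin{proof}
At the final time, $\cM_k(T)=\bar M_k$ and $\cE_k(T)=\bar E_k+O(T^{-3})$. Integrating \eqref{dM} and \eqref{dE} over $[t,T]$, for $\beta_k$ and $\beta_{k+1}$, we obtain
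\begin{align*}
\cM_k(t)-\bar M_k&\leq-\Phi_{k+1}+C\Phi_k+Ct^{-3},\\
|\cM_k(t)-\bar M_k|&\leq C(\Phi_k+\Phi_{k+1}+t^{-3}),\\
|\cE_k(t)-\bar E_k|&\leq C\theta(\Phi_k+\Phi_{k+1})+Ct^{-3}.
\end{align*}
For $\theta$ small, the first and third lines give
\[
\cS_k(t)\geq\bar E_k-W_k\bar M_k+\tfrac12W_k\Phi_{k+1}-C(\Phi_k+t^{-3}).
\]
We compare this with Lemma~\ref{lem:coer} and use the second line. For $\alpha$ small, the term $C\alpha\Phi_{k+1}$ is absorbed, and \eqref{key} follows.
\end{proof}

The parameters $\theta$, $R$ and $\alpha$ are now fixed, and constants may depend on them.

\subsection{Control of the volumes and of the positions}

We now use the separate conservation of the volume of each patch. Write $B_k=B_k(Z_k(t))$. Since $|A_k|=|B_k|$, we can set
\[
V_k=|A_k\setminus B_k|=|B_k\setminus A_k| .
\]

\begin{lemma}[Volumes]\label{lem:vol}
For all $k\leq\ell$,
\[
\mu_k\leq C\sum_{j<k}V_j,\qquad V_k\leq Cd_k^{1/2}+\sum_{j<k}V_j .
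\]
In the ordered case, $\mu_k=0$.
\end{lemma}

\begin{proof}
Only $A_1,\dots,A_k$ can meet $J_k$. For $j<k$ we have $A_j\cap J_k\subset A_j\setminus B_j$, because $B_j\subset J_j$. The function $(\xi-\lambda_k)_+$ vanishes on $A_k$, and $dX\leq\pi R^2dx$ on $J_k$. This gives the first inequality. Under \eqref{order}, $\xi\leq\lambda_k$ on $J_k$, so that $\mu_k=0$.

The set $B_k\setminus A_k$ is contained in the union of the sets $A_j\setminus B_j$, $j<k$, and of $S=B_k\cap\{\xi=0\}$. The measure of $S$ in $\R^5$ is at most $d_k/\lambda_k$. Splitting $S$ according to whether $r\leq s$ or $r>s$, we get $|S|\leq C(s^2+d_ks^{-2})$ for every $s>0$. Hence $|S|\leq Cd_k^{1/2}$.
\end{proof}

\begin{lemma}[Positions]\label{lem:pos}
Let $\eps=\xi-\sum_jH_j(Z_j)$. For all $j$,
\[
|q_j-(Z_j-W_jt)|\leq Ct\|\eps\|_1,\qquad|\dot q_j|\leq C(\|\eps\|_1+t^{-3}).
\]
\end{lemma}

\begin{proof}
The function $g_j$ equals $z-W_jt$ near $B_j$ and vanishes near the other balls. It satisfies $|g_j|\leq Ct$ and $|\partial_tg_j|+|\nabla g_j|\leq C$. The first estimate follows.

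By \eqref{evol} and \eqref{anti}, we have $\bar M_j\dot q_j=\mathcal Q(\xi)$, where
\begin{gather*}
\mathcal Q(\zeta)=\int\big(\partial_tg_j+u^z[\zeta]\,\partial_zg_j\big)\zeta-\iint\mathcal K(X,Y)\zeta(X)\zeta(Y),\\
\mathcal K(X,Y)=\partial_zG(X-Y)\big(g_j(X)-g_j(Y)\big),\qquad|\mathcal K(X,Y)|\leq C|X-Y|^{-3}.
\end{gather*}
Fix $t$. Along the exact solution $s\mapsto H_j(Z_j(t)+W_j(s-t))$, the integral of $g_j$ is constant for $s$ near $t$. Therefore $\mathcal Q(H_j(Z_j))=0$, and it suffices to estimate $\mathcal Q(\xi)-\mathcal Q(H_j(Z_j))$.

In the double integral, the terms containing $\eps$ are $O(\|\eps\|_1)$ by \eqref{conv}. The terms involving another ball are $O(t^{-3})$ or zero. In the single integral, the difference is
\[
\int\big(\partial_tg_j+u^z\partial_zg_j\big)\eps+\lambda_j\int_{B_j}\Big(u^z[\eps]+\sum_{i\neq j}u^z[H_i(Z_i)]\Big).
\]
The first term is $O(\|\eps\|_1)$ by \eqref{bdd}, and the other balls contribute $O(t^{-3})$. Finally, $r\leq a_j$ on $B_j$, so \eqref{BS} gives $|u[\eps]|\leq C(G+|\nabla G|)*|\eps|$ there. The integral of this function over $B_j$ is $O(\|\eps\|_1)$.
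\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
Let $\kappa_k=6\cdot4^{-k}$ in the general case, and $\kappa_k=3/2$ in the ordered case. We show by induction on $k\leq\ell$ that
\begin{equation}\label{ind}
d_k^2+\tau_k+\mu_k+\Phi_{k+1}\leq Ct^{-2\kappa_k},\qquad V_k\leq Ct^{-\kappa_k/2}.
\end{equation}
For $k=1$, we have $\Phi_1=\mu_1=0$ and $2\kappa_1=3$. So \eqref{ind} follows from Lemmas~\ref{lem:key} and~\ref{lem:vol}.

Assume \eqref{ind} up to $k-1$. Then $\Phi_k\leq Ct^{-2\kappa_k}$. In the general case, Lemma~\ref{lem:vol} gives $\mu_k\leq Ct^{-\kappa_{k-1}/2}=Ct^{-2\kappa_k}$, and in the ordered case $\mu_k=0$. Lemma~\ref{lem:key} now gives the first part of \eqref{ind}, and Lemma~\ref{lem:vol} gives the second.

We have $\kappa_k\geq\kappa$. Summing \eqref{dist} over the vortices with positive speeds, and the symmetric estimates over the others, we obtain \eqref{U1}. Then \eqref{pos} follows from Lemma~\ref{lem:pos}.

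It remains to bound the support in the ordered case with $y_j=x_j$. By \eqref{pos}, $|Z_j-W_jt|\leq C$. We split $\eps$ according to whether $r>R$ or $r\leq R$.

The part $\eps\one_{\{r>R\}}=\xi\one_{\{r>R\}}$ lies outside the cores. By the bound on $\tau_k$ in \eqref{ind}, its norms in $L^1(\R^5)$ and $L^1(\R^3)$ are $O(t^{-3})$. By \eqref{FS}, its velocity is $O(t^{-3/2})$. By \eqref{BS}, the velocity of $\eps\one_{\{r\leq R\}}$ at points with $r\geq2R$ is $O(\|\eps\|_1)=O(t^{-3/2})$. Thus
\[
|u|\leq Ct^{-3/2}+C\sum_j(1+|z-W_jt|)^{-3}\qquad\text{for }r\geq2R .
\]
As long as a trajectory stays in $\{r\geq2R\}$, \eqref{small} shows that each $z-W_jt$ is monotone, with derivative at least $9\sigma$ in absolute value. The integral of $|u|$ along the trajectory over such a time interval is therefore bounded by a constant. Since $r\leq R$ on the support of $\xi(T)$, we conclude that $r\leq2R+C$ on the support of $\xi(t)$.
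\end{proof}

\appendix

\section{Proof of the compactness result}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
By \eqref{conv} and \eqref{FS}, the fields $u^n=u[\xi^n]$ are bounded in $L^2\cap L^\infty(\R^3)$. The transport equation then makes $t\mapsto\one_{A_j^n(t)}$ equicontinuous for the weak-$*$ topology. Along a subsequence, these functions converge for every $t$ to limits $\eta_j(t)$. Set $u=u[\sum_j\lambda_j\eta_j]$.

Let $L\geq1$, and split the three-dimensional Biot--Savart integral at $|y|=L$. On $\{|x|\leq L/2\}$, the outer part and its gradient are bounded by $CL^{-1}\|\xi^n\|_{L^1(\R^3)}$. The inner part comes from a vorticity which is bounded by $CL$ and has compact support. It follows that $u^n$ is log-Lipschitz on each ball, uniformly in $n$ and $t$, and that $u^n(t,x)\to u(t,x)$ for all $(t,x)$.

By dominated convergence, $u$ is a weak solution of the Euler equations. Any limit of trajectories of $u^n$ is a trajectory of $u$, and the latter are unique by Osgood's criterion. Hence the flows of $u^n$ and their inverses converge locally uniformly to those of $u$. The preservation of volume and the transport of each component pass to the limit.
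\end{proof}

\end{document}
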